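\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title[The Double-Covering Problem]{First-Harmonic Resonance and the Radial Minimizer in the Double-Covering Problem of Planar Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the Dirichlet energy of area-preserving maps of the unit disk whose boundary values cover a circle twice. We prove the conjecture that the double-covering map
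\[
 U_2(re^{i\theta})=\frac r{\sqrt2}\,e^{2i\theta}
\]
is the global minimizer, and we show that there is no other minimizer. For the compressible energies $|\nabla u|^2+h(\det\nabla u)$, we prove in the same way that the singular radial equilibrium of Bauman, Owen and Phillips is the unique global minimizer. The only obstruction to a quadratic calibration is the first angular harmonic. We remove it by sweeping the disk with nested circles whose centres are driven by that harmonic. The degree two is sharp: for $n\ge3$, the $n$-covering map is not even a local minimizer.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}
Identify $\R^2$ with $\C$, write $z=x_1+ix_2=re^{i\theta}$, and let $B$ be the unit disk. For $u\in W^{1,2}(B;\C)$, put
\[
 I[u]=\int_B|\nabla u|^2\dd x,\qquad J_u=\det\nabla u,\qquad
 \partial u=\tfrac12(u_{x_1}-iu_{x_2}),
\]
where $|\nabla u|$ is the Frobenius norm. For an integer $n\ge1$, the $n$-covering map and its admissible class are
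\[
 U_n(re^{i\theta})=\frac r{\sqrt n}\,e^{in\theta},\qquad
 \cA_n=\bigl\{u\in W^{1,2}(B;\C):J_u=1\text{ a.e.},\ u=U_n\text{ on }\partial B\bigr\}.
\]
One has $J_{U_n}=1$ and $|\nabla U_n|^2=n+1/n$. On $\cA_n$, the functional $I$ is the energy of an incompressible neo-Hookean body.

The \emph{double-covering problem} asks whether $U_2$ minimizes $I$ in $\cA_2$. The example goes back to Ball \cite{Ball}. The boundary values are smooth and a minimizer exists, but for topological reasons no member of $\cA_2$ is $C^1$. The problem is therefore to identify a minimizer which is known in advance to be singular. The conjecture that it is $U_2$ is stated and examined by Bevan in \cite{Bevan}.

The earlier results known to us restrict the competitors or change the energy. Bevan \cite{Bevan} proved that $U_2$ is stationary, identified the pressure, and obtained minimality among maps whose Fourier decomposition satisfies an additional condition. Bevan and Deane \cite{BD} studied compositions of $U_n$ with area-preserving maps, and the second variation at $U_2$. Dengler and Bevan \cite{DB} constructed $x$-dependent quadratic energies which are minimized by covering maps. In the compressible case, Bauman, Owen and Phillips \cite{BOP} found a singular radial equilibrium with double-covering boundary values. Bevan and Yan \cite{BY} proved that it is the unique minimizer in a subclass of the admissible maps.

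The aim of this paper is to remove these restrictions. Our first result settles the incompressible problem, through an inequality that needs no boundary condition.

\begin{theorem}\label{thm:main}
Every $u\in W^{1,2}(B;\C)$ with $J_u=1$ almost everywhere satisfies
\begin{equation}\label{eq:main}
 \int_B|\nabla u|^2\dd x+\frac2\pi\left|\int_B\partial u\dd x\right|^2\ge\frac{5\pi}2.
\end{equation}
Consequently, $I[u]\ge I[U_2]$ for every $u\in\cA_2$. Equality holds there only for $u=U_2$.
\end{theorem}

Since $|\nabla U_2|$ is constant, the conclusion passes to other domains and other incompressible materials. In particular, it holds for every $p$-Dirichlet energy with $p\ge2$.

\begin{corollary}\label{cor:general}
Let $\Omega\subset\C$ be bounded and open, and let $\Phi:[0,\infty)\to\R$ be convex and strictly increasing. Then $U_2$ is the unique minimizer of $\int_\Omega\Phi(|\nabla u|^2)\dd x$ among all $u\in U_2+W^{1,2}_0(\Omega;\C)$ with $J_u=1$ almost everywhere.
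\end{corollary}

We next allow changes of area. Assume that
\begin{equation}\label{eq:h}
 h\in C^3(0,\infty),\qquad h''>0,\qquad h(s)\to\infty\quad(s\downarrow0),
\end{equation}
and put $I_h[u]=I[u]+\int_Bh(J_u)\dd x$.

\begin{theorem}\label{thm:compressible}
Let $b>0$ and let $h$ satisfy \eqref{eq:h}. In the class
\[
 \bigl\{u\in W^{1,2}(B;\C):J_u>0\text{ a.e.},\ u=be^{2i\theta}\text{ on }\partial B\bigr\},
\]
the energy $I_h$ has exactly one minimizer. It has the form $U=R(r)e^{2i\theta}$. Moreover, $U\in C^1(\overline B)$ and $\nabla U(0)=0$, while $\nabla U$ is not H\"older continuous at the origin with any exponent.
\end{theorem}

The radial equilibrium and its loss of regularity are due to \cite{BOP}, under the hypotheses on $h$ made there. The new assertion is its minimality and uniqueness in the full class.

The proofs share the idea of a calibration with the method of Das \cite{Das} for Maz'ya's weighted Hessian--gradient inequality. There, on the Emden--Fowler cylinder, the first angular harmonic represents affine functions and is resonant. It is split off and treated separately, an angular Poincar\'e inequality controls the other harmonics, and sharpness of the radial state is certified by a homogeneous calibration. The same structure is present here. The enclosed area is a quadratic flux which calibrates $U_2$ on every harmonic except the first, as Bevan's Fourier analysis already shows. The first harmonic on a circle is a multiple of the mean of $\partial u$ over the enclosed disk. It is resonant because a translation of $U_2$ excites it at no cost in energy.

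The new step is to add the square of this harmonic to the flux and to move the circles. Their centres solve an ordinary differential equation determined by the first two harmonics of the competitor. The motion produces a positive term which compensates for the bad harmonic. This is related in spirit to Hersch's centring argument \cite{Hersch} and to the shifts used in contraction estimates for shocks \cite{KV}. For compressible energies, we combine it with symmetrization by enclosed area, which Sivaloganathan and Spector \cite{SS} introduced for maps of degree one on annuli.

Finally, Theorem~\ref{thm:main} does not extend to higher degrees.

\begin{theorem}\label{thm:breaking}
Let $n\ge3$. There is a smooth divergence-free field, compactly supported in $B\setminus\{0\}$, whose flow $\Xi_s$ satisfies $I[U_n\circ\Xi_s]<I[U_n]$ for all small $s\ne0$. Hence $U_n$ minimizes $I$ in $\cA_n$ if and only if $n\le2$.
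\end{theorem}

As we understand it, \cite{BD} asserts that $U_n$ is minimal under inner variations for every $n$. The competitors in Theorem~\ref{thm:breaking} are smooth inner variations, so for $n\ge3$ that assertion cannot hold without a further restriction. We give the computation in full and use no result from \cite{BD}.

Section~\ref{sec:circles} expresses energy and area on fixed and on moving circles. Section~\ref{sec:calibration} contains the calibration and the choice of the centres. The minimality results are proved in Section~\ref{sec:minimality} and Theorem~\ref{thm:breaking} in Section~\ref{sec:breaking}. Section~\ref{sec:remaining} records what is left open. The compressible radial profile is constructed in the Appendix.

\section{Exact reduction to families of circles}\label{sec:circles}
We first use concentric circles, which exhibit the obstruction. We then derive the corresponding formulas for moving centres. For a function $g$ on $S^1$, we write
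\[
 \av g=\frac1{2\pi}\int_0^{2\pi}g\dd\theta,\qquad g_k=\av{ge^{-ik\theta}}.
\]

\subsection{The area flux and concentric circles}
\begin{lemma}\label{lem:green}
Let $u\in W^{1,2}(B;\C)$, let $D=B(a,r)\subset B$, and write the trace of $u$ on $\partial D$ as $u(a+re^{i\theta})=\sum_kc_ke^{ik\theta}$. Then
\begin{equation}\label{eq:green}
 \int_DJ_u\dd x=\pi\sum_{k\in\Z}k|c_k|^2,\qquad
 \int_D\partial u\dd x=\pi rc_1,\qquad
 \int_D\overline{(z-a)}\,\partial u\dd x=\pi r^2c_2.
\end{equation}
\end{lemma}
\begin{proof}
Let $u$ be smooth and put $w(\theta)=u(a+re^{i\theta})$. Stokes' theorem gives $\int_DJ_u=\pi\av{\im(\overline ww_\theta)}$, which is the first formula. For the other two, apply
\[
 \int_D\partial g\dd x=\pi r\av{g(a+re^{i\theta})e^{-i\theta}}
\]
to $g=u$ and to $g=\overline{(z-a)}\,u$. The trace map takes $W^{1,2}(D)$ continuously into $H^{1/2}(\partial D)$, so the general case follows by density.
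\end{proof}

The next identity is a form of Bevan's excess functional \cite{Bevan}. A dot denotes differentiation in $t=\log r$.

\begin{lemma}\label{lem:fixed}
Let $u=U_n+\phi\in\cA_n$, where $\phi=\sum_k\phi_k(t)e^{ik\theta}$ is smooth and compactly supported in $B\setminus\{0\}$. Then $I[u]-I[U_n]=2\pi\cG_n[\phi]$, where
\begin{equation}\label{eq:G}
 \cG_n[\phi]=\sum_{k\in\Z}\int_{-\infty}^0\Bigl(|\dot\phi_k|^2+k\Bigl(k-n+\frac1n\Bigr)|\phi_k|^2\Bigr)\dd t.
\end{equation}
\end{lemma}
\begin{proof}
Since $\Delta U_n=(1-n^2)r^{-2}U_n$, integration by parts gives
\[
 I[u]-I[U_n]=2\pi\sum_k\int\bigl(|\dot\phi_k|^2+k^2|\phi_k|^2\bigr)\dd t
 +\frac{4\pi(n^2-1)}{\sqrt n}\int r\re\phi_n\dd t.
\]
The area formula in \eqref{eq:green}, with $J_u=1$, reads $2\sqrt n\,r\re\phi_n=-\sum_kk|\phi_k|^2$. Substitution proves the claim.
\end{proof}

For $n=2$, the coefficient $k(k-3/2)$ is negative exactly when $k=1$. This single harmonic makes $\cG_2$ indefinite.

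\subsection{Moving circles}
Let $a\in C^1((0,1];\C)$ satisfy $a(1)=0$ and $|a'|\le1/4$. It extends continuously to $r=0$. Put
\[
 D_r=B(a(r),r),\qquad X(r,\theta)=a(r)+re^{i\theta},\qquad
 v=a'(r),\qquad V=1+\re(ve^{-i\theta}).
\]
Thus $3/4\le V\le5/4$ and $\av V=1$. For each $z$, the function $r\mapsto r-|z-a(r)|$ is strictly increasing. Hence the disks $D_r$ are nested, and $X$ is a bijection from $(0,1]\times S^1$ onto $\overline B\setminus\{a(0)\}$. Its Jacobian is $rV$, so it is a $C^1$ diffeomorphism.

Fix $u\in W^{1,2}(B;\C)$. At the point $X(r,\theta)$, let $N$ be the derivative of $u$ in the normal direction $e^{i\theta}$, and let $iP$ be its derivative in the tangential direction $ie^{i\theta}$. Then
\begin{equation}\label{eq:frame}
 |\nabla u|^2=|N|^2+|P|^2,\qquad J_u=\re(N\overline P).
\end{equation}
Let $c_k(r)$ be the Fourier coefficients of the trace on $\partial D_r$, and define
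\begin{equation}\label{eq:AF}
 A(r)=\int_{D_r}J_u\dd x,\qquad m(r)=\frac{A(r)}{\pi r^2},\qquad
 F(r)=\int_{D_r}|\nabla u|^2\dd x+2\pi|c_1(r)|^2.
\end{equation}

\begin{lemma}\label{lem:moving}
The function $A$ is absolutely continuous on $[0,1]$. The function $F$ is locally absolutely continuous on $(0,1]$, and $F(0^+)=0$. For almost every $r$,
\begin{gather}
 P_k=\frac{kc_k}r,\qquad m=\sum_{k\ne0}\frac{|P_k|^2}k,\qquad
 \frac{A'}{2\pi r}=\av{V\re(N\overline P)},\label{eq:Aprime}\\
 \frac{F'}{2\pi r}=\av{V(|N|^2+|P|^2)}+2\re\bigl(\overline{P_1}(VN)_1\bigr)+\re\bigl(v\overline{P_1}P_2\bigr).\label{eq:Fprime}
\end{gather}
\end{lemma}
\begin{proof}
The function $w=u\circ X$ belongs to $W^{1,2}((\delta,1)\times S^1)$ for every $\delta>0$. Its trace at $r$ is the trace of $u$ on $\partial D_r$, as one sees by smooth approximation. Since $X_r=e^{i\theta}\bigl(V+i\im(ve^{-i\theta})\bigr)$, the chain rule gives
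\[
 w_\theta=irP,\qquad
 w_r=VN+\tfrac12\bigl(ve^{-i\theta}-\overline ve^{i\theta}\bigr)P.
\]
The first equation gives $P_k=kc_k/r$, and in particular $P_0=0$. The formula for $m$ then follows from \eqref{eq:green}. The second equation shows that $c_1$ is locally absolutely continuous, with
\[
 c_1'=(VN)_1+\tfrac v2P_2.
\]
For $g\in L^1(B)$, the change of variables gives $\int_{D_r}g=\int_0^r2\pi\rho\av{Vg\circ X}\dd\rho$. Apply this to the two expressions in \eqref{eq:frame} and use $c_1=rP_1$. This yields the formulas for $A'$ and $F'$. Finally, \eqref{eq:green} and the Cauchy--Schwarz inequality give $\pi|c_1|^2\le\int_{D_r}|\partial u|^2$, so $F(0^+)=0$.
\end{proof}

\section{The first angular harmonic and the calibration}\label{sec:calibration}
The lower bound rests on an inequality on one circle. Once it is proved, we insert it in \eqref{eq:Fprime} and choose the centres so that it applies.

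\subsection{An angular inequality with drift}
Let $P\in L^2(S^1;\C)$ have $P_0=0$, and put $m=\sum_{k\ne0}|P_k|^2/k$. For $v\in\C$ and $V=1+\re(ve^{-i\theta})$, define
\begin{equation}\label{eq:Qdef}
 Q=\av{V|P|^2}-2m+2\re\bigl(v\overline{P_1}P_2\bigr).
\end{equation}
If $P_1=0$ and $v=0$, the inequality $Q\ge0$ is Wirtinger's isoperimetric inequality for curves without a first harmonic. The next lemma shows that a suitable $v$ restores it when $P_1$ is present but not too large.

\begin{lemma}\label{lem:drift}
Suppose that $m>0$ and $4|P_1|^2\le m$, and let
\begin{equation}\label{eq:v}
 v=\frac{P_1\overline{P_2}}{2\max\{|P_2|^2,m\}}.
\end{equation}
Then $Q\ge0$. If $Q=0$, then $P_k=0$ for every $k\ne2$.
\end{lemma}
\begin{proof}
Multiplying $P$ by a positive constant does not change $v$, so we may assume $m=1$. Parseval's identity gives
\begin{equation}\label{eq:Qseries}
 Q=\sum_{k\ne0}\Bigl(1-\frac2k\Bigr)|P_k|^2
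 +\re\Bigl(v\sum_{k\in\Z}\overline{P_k}P_{k+1}\Bigr)+2\re\bigl(v\overline{P_1}P_2\bigr).
\end{equation}
Put
\[
 x=|P_1|\le\tfrac12,\qquad s=\min\{|P_2|^2,1\},\qquad
 T=\sum_{k\ge3}\Bigl(1-\frac2k\Bigr)|P_k|^2,\qquad T_-=\sum_{k<0}|P_k|^2.
\]
By \eqref{eq:v},
\[
 |v|\le\tfrac14,\qquad v\overline{P_1}P_2=\tfrac12sx^2,\qquad |v||P_2|=\tfrac12sx.
\]
Since $P_0=0$, the negative frequencies in \eqref{eq:Qseries} are not coupled to the positive ones. They contribute at least $(1-|v|)T_-$. For the frequencies $k\ge3$, we have $|P_3|^2\le3T$ and
\[
 \sum_{k\ge3}|P_k||P_{k+1}|\le\frac12|P_3|^2+\sum_{k\ge4}|P_k|^2\le2T.
\]
Therefore
\begin{equation}\label{eq:Qlower}
 Q\ge\Bigl(\frac32s-1\Bigr)x^2-\frac{\sqrt3}2\,sx\sqrt T+\frac12T+\frac34T_-.
\end{equation}

If $s=1$, then \eqref{eq:Qlower} gives
\[
 Q\ge\frac{2-\sqrt3}4\,(x^2+T)+\frac34T_-,
\]
and both assertions follow.

If $s<1$, then $s=|P_2|^2$. Since $1/k\le1-2/k$ for $k\ge3$, the normalization gives $1\le x^2+s/2+T$. Hence $T\ge(3-2s)/4$. Using $\frac{\sqrt3}2x\sqrt T\le\frac12x^2+\frac38T$ in \eqref{eq:Qlower}, we obtain
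\[
 Q\ge(s-1)x^2+\frac{4-3s}8\,T
 \ge\frac{s-1}4+\frac{(4-3s)(3-2s)}{32}
 =\frac{6s^2-9s+4}{32}.
\]
The last quadratic has discriminant $-15$, so $Q>0$ in this case.
\end{proof}

\subsection{The calibration identity}
We return to the notation of Lemma~\ref{lem:moving}. The parameter $\lambda$ below will be the ratio of radial to circumferential stretch in the radial state. For $U_2$, it equals $1/2$.

\begin{lemma}\label{lem:identity}
For almost every $r$ and every $\lambda\in\R$,
\begin{equation}\label{eq:identity}
 \begin{aligned}
 \frac1{2\pi r}\Bigl(F'-2\lambda A'-4(1-\lambda^2)\frac Ar\Bigr)
 ={}&\av{V\bigl|N-\lambda P+P_1e^{i\theta}\bigr|^2}+(1-\lambda^2)Q\\
 &+(2\lambda-1)\Bigl[|P_1|^2+(1+\lambda)\re\bigl(v\overline{P_1}P_2\bigr)\Bigr].
 \end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Put $Z=\lambda P-P_1e^{i\theta}$ and $\omega=\re(v\overline{P_1}P_2)$. By \eqref{eq:Aprime} and \eqref{eq:Fprime},
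\[
 \frac{F'-2\lambda A'}{2\pi r}
 =\av{V\bigl(|N|^2-2\re(N\overline Z)+|P|^2\bigr)}+\omega
 =\av{V|N-Z|^2}+\av{V(|P|^2-|Z|^2)}+\omega.
\]
Since $\av V=1$ and $(VP)_1=P_1+\frac v2P_2$,
\[
 \av{V|Z|^2}=\lambda^2\av{V|P|^2}-(2\lambda-1)|P_1|^2-\lambda\omega.
\]
Thus the left side of \eqref{eq:identity} equals
\[
 \av{V|N-Z|^2}+(1-\lambda^2)\bigl(\av{V|P|^2}-2m\bigr)+(2\lambda-1)|P_1|^2+(1+\lambda)\omega.
\]
Now substitute $\av{V|P|^2}-2m=Q-2\omega$ and use $(1+\lambda)-2(1-\lambda^2)=(2\lambda-1)(1+\lambda)$.
\end{proof}

\subsection{The choice of the centres}
We sweep inwards from $\partial B$ with the velocity \eqref{eq:v}. If the first harmonic becomes too large for Lemma~\ref{lem:drift}, we stop. At that moment, the term $2\pi|c_1|^2$ in $F$ is already large enough to pay for the remaining disk.

\begin{proposition}\label{prop:comparison}
Let $u\in W^{1,2}(B;\C)$ satisfy $J_u>0$ almost everywhere. There is an absolutely continuous function $S$ on $[0,1]$, with $S(0)=0$, $S(1)=\int_BJ_u$ and $S'>0$ almost everywhere, which has the following properties.
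\begin{enumerate}[label=\textup{(\roman*)}]
\item If $J_u=1$ almost everywhere, then $S(r)=\pi r^2$. In general, for every convex $h:(0,\infty)\to\R$,
\[
 \int_Bh(J_u)\dd x\ge\int_0^1h\Bigl(\frac{S'}{2\pi r}\Bigr)2\pi r\dd r.
\]
\item For every continuous $\lambda:(0,1]\to[1/2,1)$,
\begin{equation}\label{eq:comparison}
 I[u]+\frac2\pi\left|\int_B\partial u\dd x\right|^2
 \ge\int_0^1\Bigl(2\lambda S'+4(1-\lambda^2)\frac Sr\Bigr)\dd r.
\end{equation}
\item If $\int_B\partial u=0$ and equality holds in \eqref{eq:comparison} for some such $\lambda$, then $u=c_0+c_2(r)e^{2i\theta}$, where $c_0$ is constant and $rc_2'=2\lambda c_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Extend the functions $\partial u$ and $J_u$ outside $B$ by $0$ and $1$, respectively. For $a\in\C$ and $0<r\le1$, define
\[
 p_1=\frac1{\pi r^2}\int_{B(a,r)}\partial u,\qquad
 p_2=\frac2{\pi r^3}\int_{B(a,r)}\overline{(z-a)}\,\partial u,\qquad
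 \mu=\frac1{\pi r^2}\int_{B(a,r)}J_u.
\]
These are continuous functions of $(a,r)$, and $\mu>0$. Hence
\[
 \mathbf v(a,r)=\frac{p_1\overline{p_2}}{2\max\{|p_2|^2,\mu,4|p_1|^2\}}
\]
is continuous. The maximum is at least $2|p_1||p_2|$, so $|\mathbf v|\le1/4$. Peano's theorem gives a solution $a\in C^1((0,1];\C)$ of
\[
 a'=\mathbf v(a,r),\qquad a(1)=0.
\]
Fix one solution and use the corresponding circles. Along it, Lemma~\ref{lem:green} gives $p_1=c_1/r$, $p_2=2c_2/r$ and $\mu=m$. In particular, $P_1=p_1$ and $P_2=p_2$ for almost every $r$, and we use these continuous representatives.

Let $r_0$ be the largest $r\in(0,1]$ for which $4|P_1|^2\ge m$, and put $r_0=0$ if there is none. Define
\[
 S(r)=A(r)\quad(r_0\le r\le1),\qquad S(r)=A(r_0)\frac{r^2}{r_0^2}\quad(0\le r<r_0).
\]
The preliminary assertions about $S$ and the first part of (i) are immediate. For the inequality in (i), apply Jensen's inequality on $D_{r_0}$ if $r_0>0$, and on each circle with $r>r_0$ for the probability measure $V\dd\theta/2\pi$. The integrals are defined in $(-\infty,\infty]$, because $h$ has an affine minorant.

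For $r>r_0$, we have $4|P_1|^2<m$, and $v=a'(r)$ is exactly \eqref{eq:v}. Thus $v\overline{P_1}P_2\ge0$, and $Q\ge0$ by Lemma~\ref{lem:drift}. Since $1/2\le\lambda<1$, all three terms on the right of \eqref{eq:identity} are nonnegative. Integrating, with $F(0)=0$, gives
\begin{equation}\label{eq:outer}
 F(1)\ge F(r_0)+\int_{r_0}^1\Bigl(2\lambda S'+4(1-\lambda^2)\frac Sr\Bigr)\dd r.
\end{equation}

Suppose $r_0>0$. The stopping condition says that $2\pi|c_1(r_0)|^2\ge A(r_0)/2$. Together with $|\nabla u|^2\ge2J_u$, this gives $F(r_0)\ge\frac52A(r_0)$. On $(0,r_0)$ we have $S/r=S'/2$, and
\[
 2\lambda+2(1-\lambda^2)=\frac52-2\Bigl(\lambda-\frac12\Bigr)^2\le\frac52.
\]
It follows that
\begin{equation}\label{eq:inner}
 F(r_0)\ge\frac52S(r_0)\ge\int_0^{r_0}\Bigl(2\lambda S'+4(1-\lambda^2)\frac Sr\Bigr)\dd r.
\end{equation}
This is also true if $r_0=0$. By \eqref{eq:green}, $F(1)$ is the left side of \eqref{eq:comparison}. Hence \eqref{eq:outer} and \eqref{eq:inner} prove (ii).

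Under the hypotheses of (iii), $P_1(1)=0$, so $r_0<1$. Equality must hold in \eqref{eq:outer}. Each term on the right of \eqref{eq:identity} therefore vanishes almost everywhere on $(r_0,1)$. Since $\lambda<1$, we get $Q=0$, and Lemma~\ref{lem:drift} gives $P_k=0$ for $k\ne2$. If $r_0$ were positive, continuity would give $P_1(r_0)=0$, which contradicts $4|P_1(r_0)|^2\ge m(r_0)>0$. Thus $r_0=0$. Then $a'=0$, so the circles are centred at the origin, and $c_k=0$ for $k\ne0,2$. The vanishing of the square in \eqref{eq:identity} gives $N=\lambda P$. Its zeroth and second Fourier coefficients read $c_0'=0$ and $rc_2'=2\lambda c_2$.
\end{proof}

\section{Minimality of the radial state}\label{sec:minimality}
The boundary condition enters through two integrals. If $u=be^{2i\theta}$ on $\partial B$, then \eqref{eq:green} gives
\begin{equation}\label{eq:boundary}
 \int_B\partial u\dd x=0,\qquad\int_BJ_u\dd x=2\pi b^2.
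\end{equation}

\subsection{Incompressible materials}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:comparison} with $\lambda=1/2$. Since $S=\pi r^2$, the right side of \eqref{eq:comparison} is $\int_0^15\pi r\dd r=5\pi/2$. This proves \eqref{eq:main}. For $u\in\cA_2$, \eqref{eq:boundary} now gives $I[u]\ge5\pi/2=I[U_2]$. If equality holds, part (iii) of the proposition gives $u=c_0+r\,c_2(1)e^{2i\theta}$. The boundary condition then forces $u=U_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
Choose $L$ with $\Omega\subset B(0,L)$, and extend $u$ by $U_2$. The map $u(Lz)/L$ belongs to $\cA_2$. By Theorem~\ref{thm:main}, the mean of $|\nabla u|^2$ over $\Omega$ is at least $5/2$, with equality only for $u=U_2$. The conclusion follows from Jensen's inequality and the strict monotonicity of $\Phi$.
\end{proof}

\subsection{Compressible materials}
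For a radial map $U=R(r)e^{2i\theta}$ with $R,R'>0$ on $(0,1]$ and $R(0^+)=0$, put
\begin{equation}\label{eq:radial}
 \lambda=\frac{rR'}{2R},\qquad d=J_U=\frac{2RR'}r,\qquad A_U=2\pi R^2,\qquad\sigma=2\lambda+h'(d).
\end{equation}
Direct substitution gives
\begin{equation}\label{eq:tight}
 A_U'=2\pi rd,\qquad 2\pi r|\nabla U|^2=2\lambda A_U'+4(1-\lambda^2)\frac{A_U}r.
\end{equation}
We need an equilibrium whose stretch ratio lies in the range allowed by Proposition~\ref{prop:comparison}. It is constructed in Appendix~\ref{app:profile}.

\begin{proposition}\label{prop:profile}
Let $b>0$ and assume \eqref{eq:h}. There is a positive $R\in C^2((0,1])$ with $R(0^+)=0$ and $R(1)=b$ such that
\begin{equation}\label{eq:EL}
 \frac12<\lambda<1,\qquad r\sigma'=4(1-\lambda^2)\qquad\text{on }(0,1].
\end{equation}
The map $U=R(r)e^{2i\theta}$ satisfies $I_h[U]<\infty$ and has the regularity properties stated in Theorem~\ref{thm:compressible}.
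\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:compressible}]
Let $U$ be this map and use the notation \eqref{eq:radial}. Let $u$ be admissible with $I_h[u]<\infty$, and take $S$ from Proposition~\ref{prop:comparison}. By \eqref{eq:boundary}, $S(1)=A_U(1)$ and
\begin{equation}\label{eq:L}
 I_h[u]\ge\int_0^1L\dd r,\qquad
 L=2\lambda S'+4(1-\lambda^2)\frac Sr+2\pi r\,h\Bigl(\frac{S'}{2\pi r}\Bigr).
\end{equation}
Use the tangent-line inequality $h(y)\ge h(d)+h'(d)(y-d)$, followed by \eqref{eq:tight} and \eqref{eq:EL}. This gives
\[
 L\ge2\pi r\bigl(|\nabla U|^2+h(d)\bigr)+\bigl(\sigma(S-A_U)\bigr)'
\]
almost everywhere. Hence, for $0<\delta<1$,
\[
 \int_\delta^1L\dd r\ge\int_{B\setminus B(0,\delta)}\bigl(|\nabla U|^2+h(J_U)\bigr)\dd x
 -\sigma(\delta)\bigl(S(\delta)-A_U(\delta)\bigr).
\]

The last term tends to zero with $\delta$. Indeed, \eqref{eq:EL} gives $|\sigma(\delta)|\le|\sigma(1)|+3|\log\delta|$, and $A_U(\delta)=O(\delta^2)$. Also, \eqref{eq:comparison} with the constant function $1/2$ shows that $S/r$ is integrable. Since $S$ is increasing,
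\[
 \frac12S(\delta)|\log\delta|\le\int_\delta^{\sqrt\delta}\frac Sr\dd r\longrightarrow0.
\]
We conclude that $I_h[u]\ge I_h[U]$.

If equality holds, it holds in \eqref{eq:L}, and therefore in \eqref{eq:comparison}. By part (iii) of Proposition~\ref{prop:comparison}, $u=c_0+c_2(r)e^{2i\theta}$ with $rc_2'=2\lambda c_2$. The boundary condition gives $c_0=0$ and $c_2(1)=b$. The function $R$ solves the same linear initial-value problem, so $u=U$.
\end{proof}

\section{Symmetry breaking for higher coverings}\label{sec:breaking}
We now test \eqref{eq:G} with one angular frequency and a long cutoff in $t$.

\begin{proof}[Proof of Theorem~\ref{thm:breaking}]
Fix an integer $j\ge1$ and a real function $0\ne\eta\in C_c^\infty(-\infty,0)$. For $L\ge1$, put $p(t)=\eta(t/L)$. Consider the field $Y$ with polar components
\[
 Y^r=jp\sin j\theta,\qquad Y^\theta=(p+\dot p)\cos j\theta.
\]
It is smooth, divergence free, and compactly supported in $B\setminus\{0\}$. Its flow $\Xi_s$ preserves area, so $U_n\circ\Xi_s\in\cA_n$. The difference $U_n\circ\Xi_s-U_n$ is smooth and is supported in a fixed compact annulus. It equals $s\phi+O(s^2)$ in $C^1$, where
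\[
 \phi=\frac{e^{in\theta}}{\sqrt n}\bigl(Y^r+inY^\theta\bigr).
\]
By Lemma~\ref{lem:fixed}, for fixed $L$,
\begin{equation}\label{eq:second}
 I[U_n\circ\Xi_s]-I[U_n]=2\pi s^2\cG_n[\phi]+O(s^3).
\end{equation}

The only nonzero Fourier coefficients of $\phi$ are
\[
 \phi_{n\pm j}=\frac i{2\sqrt n}\bigl((n\mp j)p+n\dot p\bigr).
\]
In \eqref{eq:G}, the product $p\dot p$ integrates to zero, and all other terms containing derivatives of $p$ contribute $O(1/L)$. The coefficient of $\int p^2$ is
\[
 \frac1{4n}\sum_\pm(n\pm j)\Bigl(\frac1n\pm j\Bigr)(n\mp j)^2
 =\frac{n^2-j^2}{4n}\,(2-2j^2).
\]
Thus
\begin{equation}\label{eq:symbol}
 \cG_n[\phi]=\frac{(j^2-1)(j^2-n^2)}{2n}\,L\int_\R\eta^2\dd t+O(1/L).
\end{equation}
For $n\ge3$, take $j=2$ and $L$ large. Then $\cG_n[\phi]<0$, and \eqref{eq:second} proves the first assertion. The case $n=2$ is Theorem~\ref{thm:main}, and the case $n=1$ follows from $|\nabla u|^2\ge2J_u$.
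\end{proof}

The zeros $j=1$ and $j=n$ in \eqref{eq:symbol} come from translations of the domain and of the target. For $n=2$ there is no integer between them. The second variation at $U_2$ nevertheless degenerates at both frequencies as $L\to\infty$. Thus the minimality in Theorem~\ref{thm:main} holds without coercivity of the second variation in $W^{1,2}$.

\section{The remaining problem}\label{sec:remaining}
Theorems~\ref{thm:main} and~\ref{thm:breaking} decide the minimality of $U_n$ in every degree. For $n\ge3$, they do not identify the true minimizers or the minimum energy. It would be interesting to know whether the branch point then splits into $n-1$ simple ones.

In \eqref{eq:main}, the constant $5\pi/2$ is sharp, but we do not claim that the coefficient $2/\pi$ is the smallest possible. The identity map shows that it cannot be lowered below $1/(2\pi)$. Finally, our compressible result concerns energies of the form $|\nabla u|^2+h(J_u)$. General polyconvex energies are not treated here.

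\appendix
\section{The radial profile}\label{app:profile}
We obtain the profile by a shooting argument of Wa\.zewski type.

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
For $m,\lambda>0$, put $d=2\lambda m$ and $\kappa=d\,h''(d)>0$. Consider the autonomous $C^1$ system
\begin{equation}\label{eq:system}
 \dot m=2(2\lambda-1)m,\qquad
 \dot\lambda=\frac{2\lambda\bigl[2(1-\lambda^2)-(2\lambda-1)\kappa\bigr]}{2\lambda+\kappa}.
\end{equation}
Along its solutions, with $\sigma=2\lambda+h'(d)$,
\begin{equation}\label{eq:derived}
 \frac{\dot d}d=\frac{4(1-\lambda+\lambda^2)}{2\lambda+\kappa}>0,\qquad
 \dot\sigma=2\dot\lambda+\kappa\frac{\dot d}d=4(1-\lambda^2).
\end{equation}

Solve \eqref{eq:system} backwards from $m(0)=2b^2$ and $\lambda(0)=\ell\in[1/2,1]$. While the orbit remains in the strip $1/2\le\lambda\le1$, we have $2b^2e^{2t}\le m\le2b^2$, so it can be continued. Moreover, $\dot\lambda>0$ on $\lambda=1/2$ and $\dot\lambda<0$ on $\lambda=1$. A backward orbit which reaches either side therefore leaves the strip transversally. The sets of $\ell$ for which the first exit is through the lower and the upper side are disjoint and relatively open. They contain $1/2$ and $1$, respectively. By connectedness, some $\ell$ belongs to neither. Its orbit satisfies $1/2<\lambda<1$ for all $t\le0$.

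Put $r=e^t$ and $R=r\sqrt{m/2}$. Then $R\in C^2((0,1])$, $R(1)=b$, $R\le br$ and $rR'=2\lambda R$. Hence $\lambda$, $d$ and $\sigma$ agree with \eqref{eq:radial}, and \eqref{eq:EL} holds.

By \eqref{eq:derived}, $d$ is increasing in $r$. If $d(0^+)$ were positive, $\kappa$ would be bounded along the orbit. Then $\dot d/d$ would have a positive lower bound on $(-\infty,0]$, which forces $d(0^+)=0$, a contradiction. Thus $d(0^+)=0$. Since
\[
 |\nabla U|^2=2m(1+\lambda^2)\le4d,
\]
we obtain $U\in C^1(\overline B)$ and $\nabla U(0)=0$.

The equation for $\sigma$ gives
\begin{equation}\label{eq:log}
 |h'(d(r))|\le C(1+|\log r|).
\end{equation}
By convexity, $h(d)\le h(1)+h'(d)(d-1)$, so $I_h[U]<\infty$.

Finally, suppose that $|\nabla U|\le Cr^\beta$ for some $\beta>0$. Then $d\le Cr^{2\beta}$, and hence $|\log r|\le C(1+|\log d|)$. As $r$ runs over $(0,1]$, $d$ takes every sufficiently small positive value. Thus \eqref{eq:log} gives $|h'(s)|\le C(1+|\log s|)$ for all small $s>0$. This makes $h$ bounded near zero, contrary to \eqref{eq:h}.
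\end{proof}

\begin{thebibliography}{99}
\bibitem{Ball} J.~M. Ball, Constitutive inequalities and existence theorems in nonlinear elastostatics, in \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium}, Vol.~I, Pitman, 1977, 187--241.
\bibitem{BOP} P. Bauman, N.~C. Owen and D. Phillips, Maximal smoothness of solutions to certain Euler--Lagrange equations from nonlinear elasticity, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{119} (1991), 241--263.
\bibitem{Bevan} J. Bevan, On double-covering stationary points of a constrained Dirichlet problem, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{31} (2014), 391--411.
\bibitem{BD} J.~J. Bevan and J.~H.~B. Deane, Energy minimizing $N$-covering maps in two dimensions, \emph{Calc. Var. Partial Differential Equations} \textbf{60} (2021).
\bibitem{BY} J. Bevan and X. Yan, Minimizers with topological singularities in two dimensional elasticity, \emph{ESAIM Control Optim. Calc. Var.} \textbf{14} (2008), 192--209.
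\bibitem{Das} S. Das, Critical resonance and the radial branch in Maz'ya's weighted Hessian--gradient inequality, arXiv:2611.09009 (2026).
\bibitem{DB} M. Dengler and J.~J. Bevan, A uniqueness criterion and a counterexample to regularity in an incompressible variational problem, \emph{NoDEA Nonlinear Differential Equations Appl.} \textbf{31} (2024).
\bibitem{Hersch} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris S\'er. A} \textbf{270} (1970), 1645--1648.
\bibitem{KV} M.-J. Kang and A. Vasseur, $L^2$-contraction for shock waves of scalar viscous conservation laws, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{34} (2017), 139--156.
\bibitem{SS} J. Sivaloganathan and S.~J. Spector, On the symmetry of energy-minimising deformations in nonlinear elasticity I, II, \emph{Arch. Ration. Mech. Anal.} \textbf{196} (2010), 363--394 and 395--431.
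\end{thebibliography}
\end{document}
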